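\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}
\title[Prescribed harmonic measure in negative curvature]{Negatively curved metrics with prescribed harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a metric of pinched negative curvature on the unit ball of $\R^n$, bi-Lipschitz to the hyperbolic metric. Its harmonic measure at infinity is doubling. We prove that there is no other restriction: in every dimension, each doubling probability measure on the sphere is exactly the harmonic measure of such a metric. The distance function can be prescribed at the same time, up to a bounded additive error.
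\end{abstract}

\noindent{\bf Key words:} Harmonic measure, Hadamard manifold, Green function, Doubling measure, Heat flow.

\medskip\noindent
AMS classification 31C12, 53C20, 58J32, 58J35.

\tableofcontents

\section{Introduction}

In 1983, Anderson \cite{And} and Sullivan \cite{Su} solved the Dirichlet problem at infinity on complete simply connected manifolds whose sectional curvature lies between two negative constants. The sphere at infinity of such a manifold therefore carries a harmonic measure. Anderson and Schoen \cite{AS} and Ancona \cite{Anc} then identified this sphere with the Martin boundary. Since that time one would like to know what kind of measure harmonic measure is, and how much of it is decided by the geometry at large scales.

We answer both questions for the manifolds that are bi-Lipschitz to real hyperbolic space. Let $\B$ be the unit ball of $\R^n$, $n\ge2$, let $g_0$ be its hyperbolic metric, and put $S=\partial\B$. Call a smooth metric $g$ on $\B$ \emph{admissible} if, for some positive constants $C,a,b$,
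\begin{equation}\label{1.1}
C^{-1}g_0\le g\le Cg_0\qquad\text{and}\qquad -b^2\le \operatorname{sec}_g\le -a^2 .
\end{equation}
The sphere at infinity of $g$ is then $S$, and we write $\omega_g$ for the harmonic measure seen from the origin. Our main result says that the measures $\omega_g$ are precisely the doubling probability measures on $S$. Moreover, if $\mu$ is such a measure and $g_*$ is any metric bi-Lipschitz to $g_0$, we find an admissible $g$ such that
\begin{equation}\label{1.2}
\omega_g=\mu\qquad\text{and}\qquad \sup_{x,y\in\B}\,|\dist_g(x,y)-\dist_{g_*}(x,y)|<\infty .
\end{equation}
The full statement is Theorem \ref{t51}. For example, a manifold of pinched negative curvature can have the distances of hyperbolic space, up to an additive constant, and a harmonic measure of arbitrarily small dimension.

Let us recall what was known. Most results are restrictions on harmonic measure. Kifer and Ledrappier \cite{KL} proved that its dimension is positive, and Benoist and Hulin \cite{BH} bounded the measure of a cone, above and below, by powers of its angle. The doubling property follows from this circle of results. For universal covers of closed manifolds there is also rigidity: harmonic measure is in the Patterson--Sullivan class only for symmetric spaces. See \cite{Ka, Le, BCG} and the references there.

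Less is known about which measures actually occur. When $n=2$, a doubling measure defines a quasisymmetric map of the circle, and the extension theorem of Beurling and Ahlfors \cite{BA} gives a metric of constant curvature with this harmonic measure. When $n\ge3$, constant curvature only produces Jacobians of quasiconformal maps of $S$, and these are $A_\infty$ weights \cite{Ge}. Lifts of metrics on closed manifolds give singular examples, but of a special, self-similar kind. As far as we know, the problem of describing all the measures $\omega_g$ was open in every dimension $n\ge3$.

For elliptic operators on Euclidean domains, unusual harmonic measures are obtained by making the coefficients oscillate in each Whitney cube, as in \cite{CFK}. Here the coefficients are the metric itself, and large oscillations at the unit scale create positive curvature. In addition, we cannot afford a small error at each scale, because the errors would multiply.

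We avoid the errors by choosing the Green function and its gradient lines in advance, with a flux that is conserved along the lines, and by computing the metric from them. This technique is used by David and Mayboroda \cite{DM} to construct elliptic operators outside planar Cantor sets. In our setting the lines must carry the uniform measure to $\mu$. For the curvature to be negative, they must also move apart exponentially in every direction, even where $\mu$ is very concentrated. These two demands pull in opposite directions, and the main point of the paper is that the backward heat flow of $\mu$ meets both. Transport along the heat flow was studied by Kim and Milman \cite{KM}, and the covariance formula by which we estimate it is standard in that subject \cite{MS}. Combined with Hamilton's matrix Harnack inequality \cite{Ha}, it shows that the lines never get closer, and doubling provides a definite rate of separation. We then deform the metric slowly on very large spheres, in the spirit of the warping argument of Farrell and Jones \cite{FJ}.

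Section \ref{S2} contains two computations on metrics of a special form. The gradient lines are built in Section \ref{S3} and the metric in Section \ref{S4}. We state and prove the theorem in Section \ref{S5}, and give some consequences in Section \ref{S6}.

\section{About metrics with a radial Green function}\label{S2}

Set $d=n-1$. We denote by $h$ the round metric on $S$ and by $\sigma$ its normalized volume. We use hyperbolic polar coordinates $(r,\theta)\in(0,\infty)\times S$ on $\B$, so that $g_0=dr^2+\sinh^2r\,h$. Our metric will be, up to a diffeomorphism, of the form
\begin{equation}\label{2.1}
g=N^2\,dr^2+N^{2/d}\sinh^2r\;\hat g_r .
\end{equation}
Here $N=N(r,\theta)$ is smooth and positive, and $\hat g_r$ is a smooth family of metrics on $S$ which all have the same volume form as $h$. For small $r$ we ask that $N=1$ and $\hat g_r=h$.

\begin{lemma}\label{l22}
For any such $g$, the function $G=\int_r^\infty(\sinh t)^{-d}dt$ is harmonic on $\B\setminus\{0\}$, and every harmonic function $H$ on $\B$ satisfies
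\begin{equation}\label{2.3}
H(0)=\int_S H(r,\theta)\,d\sigma(\theta)\qquad\text{for all } r>0 .
\end{equation}
\end{lemma}

\begin{proof}
The volume element of $g$ is $N^2\sinh^dr\,dr\,d\mathrm{vol}_h$. Hence
$$
N^2\sinh^dr\;\Delta_gH=\partial_r(\sinh^dr\;\partial_rH)+\dv_hX ,
$$
where $X$ is a vector field tangent to $S$ which vanishes when $H$ is radial. This gives the first claim. If $H$ is harmonic, we integrate over $S$ and find that its mean $M(r)$ satisfies $(\sinh^dr\,M')'=0$. Since $M$ is bounded near $0$, it is constant.
\end{proof}

So $G$ is a multiple of the Green function, and its gradient lines are the curves where $\theta$ is constant. The family $\hat g_r$ and the function $N$ are still at our disposal. We shall use the first to obtain negative curvature, and the second to obtain the right distances.

The curvature will be compared with that of the model metrics
\begin{equation}\label{2.4}
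m(r)^2dr^2+\sum_{i=1}^d a_i(r)^2dz_i^2 .
\end{equation}
Put $\kappa_i=a_i'/(ma_i)$. By the usual formulas for warped products, the curvature operator of \eqref{2.4} is diagonal in the basis of coordinate planes. Its entries, which are the sectional curvatures of these planes, are
\begin{equation}\label{2.5}
K(\partial_r,\partial_{z_i})=-\kappa_i^2-\frac{\kappa_i'}{m}\qquad\text{and}\qquad K(\partial_{z_i},\partial_{z_j})=-\kappa_i\kappa_j\quad(i\ne j).
\end{equation}
They are negative as soon as the $\kappa_i$ are positive and vary slowly.

\section{Gradient lines of $G$}\label{S3}

Fix a probability measure $\mu$ on $S$ which is doubling, that is, $\mu(B(x,2\varrho))\le C\mu(B(x,\varrho))$ for all $x\in S$ and $\varrho>0$. Constants may depend on $n$ and $\mu$. In this section, derivatives and distances refer to $h$ unless we say otherwise. Let $p_s$ be the heat kernel of $S$ with respect to $\sigma$, and set
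$$
u(s,x)=\int_S p_s(x,\xi)\,d\mu(\xi),\qquad\text{so that }\ \partial_su=\Delta u .
$$

\begin{lemma}\label{l31}
Let $s_1>0$. There are constants $C_{ij}$ and $\eta>0$ such that, for $0<s\le s_1$,
\begin{equation}\label{3.2}
|\nabla^i\partial_s^j\log u|\le C_{ij}\,s^{-i/2-j}\qquad\text{when } i+j\ge1,
\end{equation}
and
\begin{equation}\label{3.3}
h+2s\,\nabla^2\log u\ge\eta\,h .
\end{equation}
\end{lemma}

\begin{proof}
For $s\le2s_1$ we have the Gaussian bounds
$$
c\,s^{-d/2}e^{-C\dist(x,\xi)^2/s}\le p_s(x,\xi)\le C s^{-d/2}e^{-c\dist(x,\xi)^2/s}.
$$
Since $\mu(B(x,2^j\sqrt s))\le C^j\mu(B(x,\sqrt s))$, a sum over dyadic annuli gives
\begin{equation}\label{3.4}
u(s,x)\simeq s^{-d/2}\mu(B(x,\sqrt s)).
\end{equation}
By doubling again, $u$ is comparable to $u(s,x)$ on $[s/2,2s]\times B(x,\sqrt s)$. Then \eqref{3.2} follows from the interior estimates for the heat equation.

For \eqref{3.3}, fix $s$, $x$ and a unit vector $e$ at $x$. Consider the probability measure and the function
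$$
d\pi(\xi)=\frac{p_s(x,\xi)}{u(s,x)}\,d\mu(\xi),\qquad Y(\xi)=\partial_e\log p_s(x,\xi),
$$
where the derivative is taken in $x$. Differentiating under the integral sign, we get
$$
\nabla^2\log u\,(e,e)=\int\nabla_x^2\log p_s\,(e,e)\,d\pi+\operatorname{Var}_\pi Y .
$$
Hamilton \cite{Ha} proved that on a closed manifold with nonnegative sectional curvature and parallel Ricci tensor, every positive solution $p$ of the heat equation for $s>0$ satisfies $\nabla^2\log p\ge-h/(2s)$. We apply this to the heat kernel, and see that it is enough to prove
\begin{equation}\label{3.5}
\operatorname{Var}_\pi Y\ge c/s .
\end{equation}

Near the diagonal, $p_s(x,\xi)$ is the product of $s^{-d/2}e^{-\dist(x,\xi)^2/4s}$ by a positive function which is smooth up to $s=0$. Thus
$$
Y(\exp_x(\sqrt s\,w))=\frac{\langle w,e\rangle}{2\sqrt s}+O(1)\qquad\text{for }|w|\le2 .
$$
Let $E_\pm=\{\exp_x(\sqrt s\,w)\,;\,|w\mp e|<1/4\}$. If $s$ is smaller than some $s_0$, then $\pm Y\ge1/(4\sqrt s)$ on $E_\pm$. Each of the two sets contains a ball of radius $c\sqrt s$ and lies in $B(x,2\sqrt s)$. So $\pi(E_\pm)\ge c$, by doubling, \eqref{3.4} and the Gaussian lower bound. Therefore
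$$
\operatorname{Var}_\pi Y\ge\frac{\pi(E_+)\pi(E_-)}{4s}\ge\frac cs .
$$

Now let $s_0\le s\le s_1$. The function $Y$ is continuous, and $\int Yp_s(x,\cdot)\,d\sigma=0$. It does not vanish identically, as one sees by integrating $Yp_s(x,\cdot)$ against the spherical harmonic $\langle\xi,e\rangle$. Hence it is not constant. Since $\mu$ has full support, its variance is positive, and \eqref{3.5} follows by compactness.
\end{proof}

We now run the heat flow backwards, with a time $t$ related to $s$ by $s=e^{-2t}$. It is convenient to start exactly from the uniform density. So we take a smooth function $\beta:\R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and a number $t_0<0$, and we set
$$
f_t=1+\beta(t-t_0)\big(u(e^{-2t},\cdot)-1\big),\qquad v_t=-\frac1{f_t}\,\nabla\Delta^{-1}\partial_tf_t .
$$
Then $f_t$ is a positive probability density, and $\partial_tf_t+\dv(f_tv_t)=0$. We have $v_t=0$ for $t\le t_0$, and
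$$
v_t=2s\,\nabla\log u(s,\cdot)\qquad\text{for } t\ge t_0+1 .
$$
As $s\to\infty$, the function $u-1$ and all its derivatives tend to $0$ exponentially in $s$. We can therefore fix $t_0$, once and for all, so that $|\nabla v_t|\le1/2$ for $t\le t_0+1$. We use Lemma \ref{l31} with $s_1=e^{-2t_0}$, and we may assume $\eta\le1/2$.

Let $\Phi_t$ be the flow of $v_t$, with $\Phi_t=\mathrm{id}$ for $t\le t_0$. The continuity equation says that $(\Phi_t)_*\sigma=f_t\sigma$. By \eqref{3.2} we have $|v_t|\le Ce^{-t}$, so $\Phi_t$ converges uniformly to a continuous map $\Phi_\infty$. Since $f_t\sigma$ tends weakly to $\mu$,
\begin{equation}\label{3.6}
\dist(\Phi_t(\theta),\Phi_\infty(\theta))\le Ce^{-t}\qquad\text{and}\qquad(\Phi_\infty)_*\sigma=\mu .
\end{equation}
The curves $t\mapsto(t,\Phi_t(\theta))$ will be our gradient lines.

To measure how they separate, put $\gamma_t=e^{2t}\Phi_t^*h$. Then $\frac12\partial_t\gamma_t$ is the pullback of $e^{2t}(h+\operatorname{sym}\nabla v_t)$. By \eqref{3.2}, \eqref{3.3} and the choice of $t_0$,
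\begin{equation}\label{3.7}
\eta\,\gamma_t\le\tfrac12\partial_t\gamma_t\le C\gamma_t\qquad\text{for all }t\in\R .
\end{equation}

In \eqref{2.1} we need metrics with a fixed volume form, so we change the parameter along each line. The volume form of $\gamma_t$ is $e^{d\rho}\,\mathrm{vol}_h$, where
$$
\rho(t,\theta)=t-\frac1d\log f_t(\Phi_t(\theta)).
$$
Taking the trace in \eqref{3.7}, and using \eqref{3.2} for the derivative in $\theta$, we get
\begin{equation}\label{3.8}
\eta\le\partial_t\rho\le C\qquad\text{and}\qquad|d_\theta\rho|_{\gamma_t}\le C .
\end{equation}
Let $t=T(\rho,\theta)$ be the inverse function, and let $\wt\gamma_\rho$ be the metric on $S$ whose value at $\theta$ is that of $\gamma_{T(\rho,\theta)}$. For $\rho\le t_0$ we have $T=\rho$ and $\wt\gamma_\rho=e^{2\rho}h$. By \eqref{3.7} and \eqref{3.8}, there is $c_0>0$ such that, for all $\rho$,
\begin{equation}\label{3.9}
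\mathrm{vol}_{\wt\gamma_\rho}=e^{d\rho}\,\mathrm{vol}_h\qquad\text{and}\qquad c_0\wt\gamma_\rho\le\tfrac12\partial_\rho\wt\gamma_\rho\le c_0^{-1}\wt\gamma_\rho .
\end{equation}

In fixed coordinates on $S$ these metrics become very irregular. What matters is that they are uniformly smooth at their own scale.

\begin{lemma}\label{l310}
Let $L\ge1$, $\rho_*\ge t_0$ and $\theta_*\in S$, and put $t_*=T(\rho_*,\theta_*)$. There are coordinates $y$, with $|y|<e^{t_0}$ and centered at $\theta_*$, with the following property. For $\rho_*\le\rho\le\rho_*+L$, the matrix of $\wt\gamma_\rho$, its inverse, the function $T(\rho,\theta)-t_*$, and the map $\theta\mapsto\Phi_{T(\rho,\theta)}(\theta)$ with values in $(S,e^{2t_*}h)$, are bounded in every $C^j$ norm. The bounds depend on $j$ and $L$, but not on $(\rho_*,\theta_*)$.
\end{lemma}

\begin{proof}
Put $h_*=e^{2t_*}h$. Since $t_*\ge t_0$, the spheres $(S,h_*)$ have uniformly bounded geometry. Let $y$ be the composition of $\Phi_{t_*}$ with normal coordinates for $h_*$ at $\Phi_{t_*}(\theta_*)$.

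Consider a range of times $|t-t_*|\le L'$. By \eqref{3.2}, the field $v_t$ and all its derivatives in $(t,x)$ are bounded there with respect to $h_*$, with constants that depend on $L'$. So are the derivatives of positive order of $\log f_t$. Hence the same holds for the derivatives of the flow $\Psi_t=\Phi_t\circ\Phi_{t_*}^{-1}$ and of its inverse.

In the coordinates $y$, the metric $\gamma_t$ is $e^{2(t-t_*)}\Psi_t^*h_*$. The function $\rho(t,\theta)-\rho_*$ vanishes at $(t_*,0)$ and has bounded derivatives. By \eqref{3.8}, the values of $T$ that we need lie in the range $|t-t_*|\le(L+C)/\eta$. Since $\partial_t\rho\ge\eta$, the implicit function theorem bounds the derivatives of $T$. The lemma follows by composition.
\end{proof}

\section{Construction of the metric}\label{S4}

Fix a Riemannian metric $g_*$ on $\B$ which is bi-Lipschitz to $g_0$. From now on constants may also depend on $g_*$. The construction has two large parameters: first a length $L$, and then a radius $R$. We keep the metrics $\wt\gamma_\rho$ only at the levels $\rho_k=t_0+kL$, $k\ge0$, and we interpolate slowly between them.

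We shall use two standard facts about geodesic Gromov hyperbolic spaces \cite[Chapter III.H]{BrH}. A quasi-geodesic lies within bounded Hausdorff distance of any geodesic with the same endpoints (the Morse lemma), and
\begin{equation}\label{4.1}
\dist(x,y)=\dist(0,x)+\dist(0,y)-2\dist(0,[x,y])+O(1).
\end{equation}
They apply to every metric on $\B$ which is bi-Lipschitz to $g_0$.

\medskip
We start with the data that describe the $k$th step. Define an endomorphism $A_k$ of the tangent bundle of $S$, self-adjoint for $\wt\gamma_{\rho_k}$, by
$$
\wt\gamma_{\rho_{k+1}}=\wt\gamma_{\rho_k}\big(e^{2LA_k}\,\cdot\,,\cdot\big).
$$
By \eqref{3.9}, its trace is $d$ and its eigenvalues lie in $[c_0,c_0^{-1}]$.

For $t\ge t_0$, let $D(t,x)$ be the $g_*$-distance from $0$ to the point with polar coordinates $(t-t_0,x)$. This function is Lipschitz for the metric $dt^2+e^{2t}h$. The radii of $\B$ are uniform quasi-geodesics for $g_*$, so the Morse lemma gives
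\begin{equation}\label{4.2}
c(t'-t)-C\le D(t',x)-D(t,x)\le C(t'-t)\qquad\text{for } t'\ge t\ge t_0 .
\end{equation}
With a partition of unity at a fixed scale for $dt^2+e^{2t}h$, we find a smooth function $\wt D$ such that $|\wt D-D|\le C$ and all the derivatives of positive order of $\wt D$ are bounded for this metric. Put $\ell_0=0$ and, for $k\ge1$,
$$
\ell_k(\theta)=\wt D(t,\Phi_t(\theta)),\qquad\text{where } t=T(\rho_k,\theta).
$$
Finally put $q_k=(\ell_{k+1}-\ell_k)/L$.

By \eqref{3.6}, the point $(t,\Phi_t(\theta))$ is at bounded distance from $(t,\Phi_\infty(\theta))$. By \eqref{3.8}, $T(\rho_{k+1},\theta)-T(\rho_k,\theta)$ is comparable to $L$. So \eqref{4.2} shows that there is $\varepsilon\in(0,1)$, \emph{independent of $L$}, such that for all large $L$
\begin{equation}\label{4.3}
\text{$q_k$ and the eigenvalues of $A_k$ lie in $[\varepsilon,\varepsilon^{-1}]$.}
\end{equation}
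Choose a smooth function $\chi:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, with $0\le\chi'\le1+\varepsilon/2$. Then
\begin{equation}\label{4.4}
\varepsilon/2\le1+\chi'\,(\alpha-1)\le2/\varepsilon\qquad\text{whenever }\varepsilon\le\alpha\le\varepsilon^{-1}.
\end{equation}

\medskip
We can now define the metric. We link $r$ to $\rho$ by $\rho=r-R+t_0$. For $r\le R$ we take $\hat g_r=h$ and $\ell=r$. For $r\ge R$ we write $\rho=\rho_k+L\tau$ with $0\le\tau\le1$, and we set
\begin{align}
\hat g_r&=e^{-2\rho_k}\,\wt\gamma_{\rho_k}\big(e^{2L\chi(\tau)(A_k-I)}\,\cdot\,,\cdot\big),\label{4.5}\\
\ell(r,\theta)&=R+\ell_k+L\tau+L\chi(\tau)(q_k-1).\label{4.6}
\end{align}
On both sides of the level $\rho=\rho_k$, these formulas reduce to $\hat g_r=e^{-2\rho_k}\wt\gamma_{\rho_k}$ and $\ell=R+\ell_k+\rho-\rho_k$. So $\hat g_r$ and $\ell$ are smooth for $r>0$. Since $A_k-I$ has trace zero, \eqref{3.9} shows that $\hat g_r$ has the volume form of $h$.

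We want $\ell$ to be the distance to the origin. Put
$$
m=\partial_r\ell\qquad\text{and}\qquad w=\frac{|d_\theta\ell|^2_{\hat g_r}}{\sinh^2r}.
$$
For $r\ge R$ we have $m=1+\chi'(\tau)(q_k-1)$, which lies in $[\varepsilon/2,2/\varepsilon]$. Let $N$ be the positive solution of
\begin{equation}\label{4.7}
m^2N^{-2}+wN^{-2/d}=1 .
\end{equation}
The left-hand side decreases from $+\infty$ to $0$ as $N$ increases, with a nonzero derivative. So $N$ exists, is unique, and is a smooth function of $(m,w)$. It is equal to $m$ when $w=0$; in particular $N=1$ for $r\le R$.

We define $g$ by \eqref{2.1}. It coincides with $g_0$ for $r\le R$. Equation \eqref{4.7} says that $|\nabla\ell|_g=1$ away from $0$. Since $\ell$ is proper and equals $r$ near $0$, we get
\begin{equation}\label{4.8}
\dist_g(0,\cdot)=\ell .
\end{equation}
Indeed $\ell$ is $1$-Lipschitz, and the flow of $-\nabla\ell$ brings each point to the origin in time $\ell$. In particular $g$ is complete.

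\begin{lemma}\label{l49}
If $L$ is large enough, and then $R$ is large enough, the curvature operator of $g$ lies between two negative constants, and all the covariant derivatives of the curvature tensor are bounded.
\end{lemma}

\begin{proof}
Only the region $r\ge R$ is in question. Fix $k$ and $\theta_*$, and let $\rho\in[\rho_k,\rho_{k+1}]$. We use the coordinates $y$ that Lemma \ref{l310} gives at $(\rho_k,\theta_*)$. Let $\Gamma(\rho,y)$ be the matrix of $e^{2\rho}\hat g_r$.

By that lemma, $A_k$, $q_k$, $\Gamma$, $\Gamma^{-1}$, $m$ and $d_\theta\ell$ are bounded in every $C^j$ norm, by constants that depend on $L$ but not on $k$, $\theta_*$ or $R$. Put $\lambda=e^{R-t_0}/2$, so that
$$
\sinh r=\lambda e^{\rho}(1-e^{-2r}).
$$
Then $w=O(\lambda^{-2})$, and hence $N-m=O(\lambda^{-2})$, in every $C^j$ norm. In the coordinates $(r,z)$, with $z=\lambda y$, we have
$$
g=N^2dr^2+N^{2/d}(1-e^{-2r})^2\sum_{i,j}\Gamma_{ij}(\rho,z/\lambda)\,dz_i\,dz_j .
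$$
All the derivatives of these coefficients are bounded, which proves the last assertion of the lemma. Moreover, each derivative in $z$ brings a factor $\lambda^{-1}$. So along the line $z=0$, the coefficients of $g$ and their derivatives of order at most two differ by at most $C(L)e^{-R}$ from those of the frozen metric
$$
m(r,\theta_*)^2dr^2+m(r,\theta_*)^{2/d}\sum_{i,j}\Gamma_{ij}(\rho,0)\,dz_i\,dz_j .
$$
Consequently the two curvature operators differ there by at most $C(L)e^{-R}$.

Let $\alpha_1,\dots,\alpha_d$ be the eigenvalues of $A_k$ at $\theta_*$. In an eigenbasis, the frozen metric has the form \eqref{2.4}, with
$$
a_i=m^{1/d}\exp\big(L\tau+L\chi(\tau)(\alpha_i-1)\big).
$$
Therefore
$$
\kappa_i=\frac1m\Big(1+\chi'(\tau)(\alpha_i-1)+\frac{m'}{d\,m}\Big).
$$
Each derivative in $r$ of a function of $\tau$ brings a factor $1/L$. By \eqref{4.3}, we get $|m'|+|m''|+|\kappa_i'|\le C/L$, with a constant $C$ that does not depend on $L$. By \eqref{4.4}, we have $\varepsilon^2/8\le\kappa_i\le8/\varepsilon^2$ when $L$ is large.

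We fix $L$ so large that all the quantities \eqref{2.5} are at most $-\varepsilon^4/128$. They are also bounded below. Then we fix $R$ so large that the error $C(L)e^{-R}$ is less than $\varepsilon^4/256$.
\end{proof}

The parameters $L$ and $R$ are now fixed, and constants may depend on them. It remains to move the lines $\theta=\text{const}$ to the position that we chose for them in Section \ref{S3}. Define $F:\B\to\B$, in polar coordinates, by
\begin{equation}\label{4.10}
F(r,\theta)=\big(t-t_0+R,\ \Phi_t(\theta)\big),\qquad t=T(r-R+t_0,\theta).
\end{equation}
This is a diffeomorphism, and it is the identity for $r\le R$.

\begin{lemma}\label{l411}
The metric $F_*g$ is bi-Lipschitz to $g_0$, and $\dist_{F_*g}-\dist_{g_*}$ is bounded on $\B\times\B$.
\end{lemma}

\begin{proof}
For $r\ge R$, the function $N$ is comparable to $1$. By \eqref{4.5} and \eqref{3.9}, the metrics $\sinh^2r\,\hat g_r$ and $\wt\gamma_\rho$ are both comparable to $\wt\gamma_{\rho_k}$. So $g\simeq d\rho^2+\wt\gamma_\rho$. By \eqref{3.8}, in the coordinates $(t,\theta)$ this is comparable to $dt^2+\gamma_t$. In the coordinates $(t,x)$, where $x=\Phi_t(\theta)$, we have
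$$
dt^2+\gamma_t=dt^2+e^{2t}|dx-v_t\,dt|^2\simeq dt^2+e^{2t}h ,
$$
because $e^t|v_t|\le C$. The last metric is comparable to $g_0$, which proves the first claim.

Let $\rho\in[\rho_k,\rho_{k+1}]$. The quantities $\ell(r,\theta)$, $\ell_k(\theta)$, $D(t,\Phi_t(\theta))$ and $\dist_{g_*}(0,F(r,\theta))$ differ by bounded amounts, by their definitions. With \eqref{4.8}, this shows that
$$
|\dist_{F_*g}(0,x)-\dist_{g_*}(0,x)|\le C\qquad\text{for all }x\in\B .
$$
Now take two points $x,y\in\B$. By the Morse lemma, the geodesics that join them for $F_*g$ and for $g_*$ are at bounded Hausdorff distance from each other. So the two values of $\dist(0,[x,y])$ also differ by a bounded amount. We conclude with \eqref{4.1}.
\end{proof}

\section{The main theorem}\label{S5}

Let $g$ be an admissible metric, as in \eqref{1.1}. The identity is a quasi-isometry between $g$ and $g_0$, so the geometric compactification of $(\B,g)$ is the closed ball. By \cite{And, Su}, each $\varphi\in C(S)$ has a unique continuous extension $H$ to the closed ball which is $g$-harmonic in $\B$. The harmonic measure $\omega_g^x$ is defined by $H(x)=\int\varphi\,d\omega_g^x$, and $\omega_g=\omega_g^0$.

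\begin{theorem}\label{t51}
Let $n\ge2$, and let $\mu$ be a Borel probability measure on $S$. There is an admissible metric $g$ such that $\omega_g=\mu$ if and only if $\mu$ is doubling.

Suppose that $\mu$ is doubling, and let $g_*$ be any Riemannian metric on $\B$ which is bi-Lipschitz to $g_0$. Then we can choose $g$ so that, in addition,
$$
\sup_{x,y\in\B}\,|\dist_g(x,y)-\dist_{g_*}(x,y)|<\infty ,
$$
the curvature operator of $g$ lies between two negative constants, and all the covariant derivatives of its curvature tensor are bounded.
\end{theorem}

\begin{proof}
Suppose that $\mu$ is doubling, and take the metric $F_*g$ of Section \ref{S4}. By Lemmas \ref{l49} and \ref{l411}, it is admissible and has all the additional properties. Let us compute its harmonic measure.

Let $\varphi\in C(S)$, and let $H$ be its harmonic extension for $F_*g$. Then $H\circ F$ is harmonic for $g$, and \eqref{2.3} gives
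$$
H(0)=\int_S H(F(r,\theta))\,d\sigma(\theta)\qquad\text{for all }r>0 .
$$
By \eqref{4.10} and \eqref{3.6}, $F(r,\theta)$ tends to the boundary point $\Phi_\infty(\theta)$ as $r\to\infty$. Hence
$$
H(0)=\int_S\varphi\circ\Phi_\infty\,d\sigma=\int_S\varphi\,d\mu ,
$$
and the harmonic measure is $\mu$.

The converse is essentially known, and we recall the argument. Let $g$ be admissible, with Green function $G$. We use two published estimates.

The first is Ancona's inequality \cite{Anc}. If $x$ is at bounded distance from the geodesic $[0,z]$, and at distance at least $1$ from its endpoints, then $G(0,z)\simeq G(0,x)G(x,z)$. The density $d\omega^x_g/d\omega_g$ at $\xi'\in S$ is the Martin kernel $\lim_{z\to\xi'}G(x,z)/G(0,z)$ \cite{AS, Anc}. So it is comparable to $1/G(0,x)$ when $x$ is at bounded distance from the ray $[0,\xi')$ and not too close to $0$.

The second is the lower bound of Benoist and Hulin \cite{BH}. A closed cone with vertex $x$ and angle $\vartheta$ has $\omega_g^x$-measure at least $c(\vartheta)>0$, uniformly in $x$. They prove this for the harmonic measures of all the spheres centered at $x$, and it passes to the limit.

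Let $\xi\in S$, let $\varrho$ be small, and let $x$ be the point with polar coordinates $(\log(1/\varrho),\xi)$. For $\xi'\in B(\xi,2\varrho)$, the $g_0$-ray from $0$ to $\xi'$ passes at bounded distance from $x$. By the Morse lemma, so does the $g$-ray. Hence
$$
\omega_g(E)\simeq G(0,x)\,\omega_g^x(E)\qquad\text{for }E\subset B(\xi,2\varrho).
$$
Next, two $g$-rays from $x$ that make a small angle stay close for a long time, because of the lower curvature bound. By the Morse lemma again, $B(\xi,\varrho)$ contains the trace at infinity of a cone with vertex $x$ and a fixed angle. So $\omega_g^x(B(\xi,\varrho))\ge c$, and
$$
\omega_g(B(\xi,2\varrho))\le CG(0,x)\le C'\omega_g(B(\xi,\varrho)).
$$
When $\varrho$ is not small, $\omega_g(B(\xi,\varrho))\ge c$ by the cone estimate at $0$. Thus $\omega_g$ is doubling.
\end{proof}

\section{Consequences and variants}\label{S6}

We first look at \underline{very singular harmonic measures}. If we take $g_*=g_0$, the Gromov products $(\xi|\xi')_0$ of $g$ and $g_0$ differ by a bounded amount. So the visual quasi-distance $e^{-(\xi|\xi')_0}$ of $g$ is comparable to $|\xi-\xi'|$, and Hausdorff dimension on $S$ has an intrinsic meaning for $g$. Wu \cite{Wu} proved that a compact doubling metric space carries doubling measures which give full mass to sets of arbitrarily small dimension. We obtain the following.

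\begin{corollary}
For each $n\ge2$ and $\delta>0$, there is an admissible metric on $\B$ whose distance function differs from the hyperbolic one by a bounded amount, and whose harmonic measure is carried by a set of Hausdorff dimension less than $\delta$.
\end{corollary}

The curvature bounds have to depend on $\delta$. Indeed, the upper estimate for cones in \cite{BH} bounds the dimension from below in terms of $n$, $a$ and $b$.

\medskip
In the other direction, we can obtain \underline{very regular harmonic measures} on spaces that are far from symmetric. Let $g_*$ be the lift to $\B$ of an arbitrary Riemannian metric on a closed hyperbolic manifold. Its Patterson--Sullivan measure is Ahlfors regular for a visual distance of $g_*$ \cite{Co}. This distance is quasisymmetric to the round one, so the measure is doubling on $S$, and Theorem \ref{t51} applies to it.

\begin{corollary}
For each such $g_*$, there is an admissible metric $g$, with $\dist_g-\dist_{g_*}$ bounded, whose harmonic measure is the Patterson--Sullivan measure of $g_*$. In particular, $\omega_g$ is comparable to the Hausdorff measure of a visual distance of $g$.
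\end{corollary}

Thus the rigidity recalled in the introduction disappears when one allows a bounded change of the distances that is not invariant under the group.

\medskip
There is also a version with \underline{an exactly hyperbolic Green function}. Suppose that we give up the control of $\dist_g-\dist_{g_*}$, and take $\ell=r$ in Section \ref{S4}. Then $q_k=1$, $w=0$ and $N=1$. The proofs of Lemma \ref{l49}, of the first part of Lemma \ref{l411}, and of the identity $\omega_{F_*g}=\mu$ are unchanged. Now $r$ is the distance to the origin, and the gradient lines of $G$ are the geodesic rays from $0$. So each doubling probability measure $\mu$ comes from an admissible metric for which the volume density in polar coordinates at $0$, and the Green function with pole at $0$, are the same functions of the distance as in hyperbolic space. For this metric, $\mu$ is at the same time the harmonic measure and the law of the endpoint of a geodesic that leaves $0$ in a uniformly random direction.

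\medskip
Finally, one can ask the same question in \underline{other quasi-isometry classes}, for instance that of complex hyperbolic space. The argument of Section \ref{S4} only needs an expanding family of metrics as in \eqref{3.9}, with the uniform smoothness of Lemma \ref{l310}. But our proof of \eqref{3.7} uses the fact that the spheres of real hyperbolic space grow at the same rate in all directions, and we have not proved a substitute for it in the anisotropic case.

\end{document}
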